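\documentclass[11pt,reqno]{article}
\usepackage{amsthm,amsmath,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{algorithm}{Algorithm}
\newtheorem*{algorithm*}{Algorithm}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ps}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\argmin}{argmin}

\title{Accelerated gradient descent with the entropic cost}
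\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Gradient descent with the Kullback--Leibler cost converges at rate $1/n$ on smooth convex objectives, and on that class acceleration is known to be impossible. We prove that the rate $1/n^2$, up to logarithms, is attained when the partial derivatives of the objective are nondecreasing and concave. The method is deterministic and uses one gradient per iteration. It gives accelerated rates, independent of the data, for the problems solved by latent EM (Richardson--Lucy), by the classical and classical--quantum Blahut--Arimoto algorithms, and by the multiplicative algorithm for D-optimal design. It also solves packing and covering linear programs to relative accuracy $\eps$ with $\tilde O(1/\eps)$ matrix--vector products. The best width-independent bound known to us was $\tilde O(1/\eps^2)$.

\setcounter{tocdepth}{2}
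\tableofcontents

\section{Introduction}

Léger and Aubin-Frankowski \cite{LAF} wrote a large family of algorithms as gradient descent with a general cost $c(x,y)$. They derived a common rate $1/n$ from the five-point property of Csiszár and Tusnády \cite{CT}. For the quadratic cost, Nesterov's method \cite{Nes} improves this rate to $1/n^2$. Two questions follow.
\begin{enumerate}[(i)]
\item Which hypothesis, added to smoothness and convexity, allows acceleration for a cost that is far from quadratic?
\item Does it hold for the problems that motivate the theory, such as maximum likelihood estimation and channel capacity?
\end{enumerate}
The cost behind these problems is the Kullback--Leibler divergence
\[
\KL(x|y)=\sum_{i=1}^d\Big(x_i\log\frac{x_i}{y_i}-x_i+y_i\Big),
\]
and we answer both questions for this cost.

Regarding (i), some extra hypothesis is needed. Dragomir, Taylor, d'Aspremont and Bolte \cite{DTAB} showed that $1/n$ cannot be improved over all Bregman costs. Aguirre and Ostrovskii \cite{AO26} recently proved the same for $\KL$ itself, on the simplex in dimension of order $n^2$. The usual remedy is a ``triangle scaling'' inequality for the cost \cite{HRX}. With the exponent needed for the rate $1/n^2$, this inequality is false for $\KL$.

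Regarding (ii), the benchmark is the bound $(\log d)/n$. For channel capacity it goes back to Arimoto \cite{Ari} in 1972. It holds for all data, however close the solution is to the boundary. We know of no earlier first-order method with a faster rate and the same uniformity.

\paragraph{Summary of the paper.}
Let $f$ be a convex function on $X=(0,\infty)^d$. We leave the cost alone and use the order structure of $X$. Our extra hypothesis is that \emph{every partial derivative $\partial_if$ is nondecreasing and concave}. The algorithm is an accelerated mirror descent with three constant parameters $\tau,\eta,\delta$.

\begin{algorithm*}
With operations taken coordinatewise, and $z_n=\delta e^{s_n}$,
\begin{align*}
y_n&=(1-\tau)x_n+\tau z_n,\\
s_{n+1}&=\big((1-\tau)s_n-\eta\nabla f(y_n)\big)_+,\\
x_{n+1}&=(1-\tau)x_n+\tau z_{n+1}.
\end{align*}
\end{algorithm*}

We measure smoothness by the inequality $\nabla^2f(x)x\le L\big(\one+(\nabla f(x))_-\big)$, and we make a mild coercivity assumption. Our main result is Theorem~\ref{thm:main}. In abridged form it reads as follows.

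\begin{theorem*}
For every $\eps\in(0,\frac12]$ there are explicit parameters such that
\[
f(x_n)\le f(x)+\eps\,(1+\norm{x}_1)\qquad\text{for all }x\in X,
\]
as soon as $n\ge N$, where $N=\tilde O\big(L+\sqrt{L/\eps}\,\big)$.
\end{theorem*}

Here $\tilde O$ hides logarithmic factors. The proof shows that triangle scaling, although false in general, holds along the iterates. First, $x_n$ can shrink only slowly. Hence a partial derivative can become negative only slowly, and the algorithm reacts long before it is very negative. So $z_n$ grows slowly. Second, slow growth means that many copies of $z_n$ have already been averaged into $x_n$. By concavity, a coordinate with high curvature in the direction $z_n$ then has a large positive derivative. Such a coordinate has already been pushed down to the floor $\delta$, where it does not move.

\paragraph{Main contributions.}
\begin{enumerate}[(a)]
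\item We identify an order condition under which descent with the entropic cost can be accelerated, and we prove the rate $\tilde O(1/n^2)$ together with a dual certificate.
\item We reduce the number of iterations from $O(\eps^{-1}\log d)$ to $O(\eps^{-1/2}\log^{5/2}(d/\eps))$ for latent EM, channel capacity and D-optimal design. The constants are universal, and each iteration uses the same operations as the classical algorithm.
\item We solve packing and covering linear programs, primal and dual, in $\tilde O(1/\eps)$ parallel iterations, with no dependence on the width. This attains in parallel the dependence on $\eps$ that was known for sequential randomized methods.
\end{enumerate}

Section~\ref{sec:class} describes the class of objectives. Section~\ref{sec:algo} contains the algorithm and its analysis, and Section~\ref{sec:examples} the applications. The proofs use only elementary calculus and, in Sections~\ref{sec:ba} and~\ref{sec:dopt}, standard facts about matrix functions.

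\section{Objectives with a monotone concave gradient}\label{sec:class}

Inequalities between vectors are coordinatewise, $\one=(1,\dots,1)$, and $a_\pm=\max(\pm a,0)$. We write $\preceq$ for the order on symmetric matrices and
\[
f(x'|x)=f(x')-f(x)-\ps{\nabla f(x),x'-x}
\]
for the Bregman divergence of $f$.

\subsection{Assumptions}

Let $X=(0,\infty)^d$ and $f\colon X\to\R$. We assume the following.
\begin{enumerate}[label=\normalfont\textbf{(A\arabic*)}]
\item\label{A1} $f$ is convex and of class $C^2$.
\item\label{A2} For each $i$, the function $\partial_if$ is concave on $X$ and nondecreasing in every variable.
\item\label{A3} There is $L\ge1$ such that $(\nabla^2f(x)x)_i\le L\big(1+(\partial_if(x))_-\big)$ for all $x\in X$ and all $i$.
\item\label{A4} There is $R\ge1$ such that $\partial_if(x)\ge0$ whenever $x_i\ge R$.
\end{enumerate}

Assumption \ref{A3} bounds the change of the gradient under a dilation of $x$. In every example below it is Euler's identity for a homogeneous function. Assumption \ref{A4} expresses coercivity, and $R$ enters our bounds only through a logarithm.

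\subsection{Consequences of the order structure}

The next lemma collects the consequences we need. It is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:basic}
Suppose that \ref{A1}--\ref{A3} hold, and let $x,x',z\in X$.
\begin{enumerate}[(i)]
\item For all $h\in\R^d$, $\displaystyle\ps{\nabla^2f(x)h,h}\le\sum_i(\nabla^2f(x)z)_i\,\frac{h_i^2}{z_i}$.
\item If $x'\ge x$ then $\nabla^2f(x')\preceq\nabla^2f(x)$.
\item Let $0\le\sigma\le\frac1{2L}$. If $x'\ge e^{-\sigma}x$ and $\partial_if(x)\ge-1$, then $\partial_if(x')\ge\partial_if(x)-4L\sigma$.
\end{enumerate}
\end{lemma}

Statement (i) is local in the coordinates: only the indices with $h_i\ne0$ contribute to the right-hand side. This will be essential.

\begin{remark}[Relation to $c$-concavity]
Suppose that $\nabla^2f(x)x\le L\one$. Then (i) with $z=x$ gives $\nabla^2f(x)\preceq L\operatorname{diag}(1/x_i)$. This is relative smoothness \cite{BBT,LFN}, the local form of $c$-concavity for $c=L\KL$ \cite[Section 4.1]{LAF}. For the same cost, cross-convexity is ordinary convexity. These two properties give the rate $1/n$, and they define the class for which \cite{AO26} rules out acceleration. The additional information we use is \ref{A2}.
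\end{remark}

\section{Accelerated descent with the entropic cost}\label{sec:algo}

Throughout this section \ref{A1}--\ref{A4} are in force.

\subsection{Main algorithm}

Fix an integer $k\ge4$ and set $\Lambda=k^2/12$. Let $\tau>0$ and $\delta\in(0,1]$ satisfy
\begin{equation}\label{eq:admissible}
\tau\le\frac1{40k^3L},\qquad \log\frac{2R}{\tau\delta}\le\Lambda.
\end{equation}
Define
\begin{equation}\label{eq:param}
\theta=1-\tau,\qquad \gamma=\frac1{4k},\qquad \eta=\frac1{160k^4L\tau},\qquad \mu=\frac\tau\eta=160k^4L\tau^2 .
\end{equation}
The first condition in \eqref{eq:admissible} gives $\gamma\le\eta$. In the end $\Lambda$ will be of logarithmic size, and $1/\tau$ will be the number of iterations up to a logarithm.

\begin{algorithm}[Accelerated descent with the entropic cost]\label{algo}
Start from $x_0=R\one$ and $z_0=\delta\one$, and repeat
\begin{align}
y_n&=\theta x_n+\tau z_n,\label{eq:y}\\
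z_{n+1}&=\argmin_{z\ge\delta\one}\;\eta\ps{\nabla f(y_n),z}+\theta\KL(z|z_n)+\tau\KL(z|\delta\one),\label{eq:z}\\
x_{n+1}&=\theta x_n+\tau z_{n+1}.\label{eq:x}
\end{align}
\end{algorithm}

Step \eqref{eq:z} is explicit. In the variable $s_n=\log(z_n/\delta)\ge0$ it reads
\begin{equation}\label{eq:s}
s_{n+1}=\big(\theta s_n-\eta\nabla f(y_n)\big)_+ .
\end{equation}

To avoid special cases in the first iterations, we extend the sequences to negative times. For $n\le0$ let $z_n=\delta\one$ and $x_n=(\delta+(R-\delta)\theta^n)\one$, and define $y_n$ by \eqref{eq:y}. Then $x_n\ge R\one$ for $n\le0$, and $y_n=x_{n+1}$ for $n<0$. By \ref{A4} the gradient is nonnegative at all these points. Therefore \eqref{eq:y}, \eqref{eq:x} and \eqref{eq:s} hold for every $n\in\mathbb Z$. In particular, for all $n\in\mathbb Z$,
\begin{equation}\label{eq:shrink}
x_{n+1}\ge\theta x_n,\qquad y_n\ge\theta x_n,\qquad (1+\theta)x_n=y_n+\theta x_{n-1}.
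\end{equation}

\subsection{Triangle scaling along the iterates}

We first adapt Lemma~\ref{lem:basic}(iii) to our parameters. Since $\tau\le1/5$ we have $\theta\ge e^{-5\tau/4}$. Take $\sigma=5k^3\tau/4$, so that $L\sigma\le1/32$ and $4\eta L\sigma=\gamma/8$. As $\gamma\le\eta$, we obtain for every integer $0\le m\le k^3$,
\begin{equation}\label{eq:slow}
\eta\,\partial_if(x)\ge-\gamma\ \text{ and }\ x'\ge\theta^mx
\quad\Longrightarrow\quad
\eta\,\partial_if(x')\ge\eta\,\partial_if(x)-\frac\gamma8 .
\end{equation}

\begin{prop}[Slow growth]\label{prop:growth}
For all $n\in\mathbb Z$,
\[
\eta\nabla f(x_n)\ge-\gamma\one,\qquad s_{n+1}\le s_n+2\gamma\one,\qquad s_n\le\Lambda\one.
\]
\end{prop}

\begin{proof}
The first inequality holds for $n\le0$. Fix $n\ge1$ and suppose that
\begin{equation}\label{eq:ind}
\eta\nabla f(x_t)\ge-\gamma\one\qquad\text{for all }t<n.
\end{equation}
We prove the second inequality at times $t<n$, the third at times $t\le n$, and the first at time $n$. The proposition then follows by induction.

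Let $t<n$. By \eqref{eq:shrink} and \eqref{eq:slow} we have $\eta\nabla f(y_t)\ge-2\gamma\one$. Hence $s_{t+1}\le s_t+2\gamma\one$ by \eqref{eq:s}.

If $z_{t,i}\ge R/\tau$ then $y_{t,i}\ge R$, so $\partial_if(y_t)\ge0$ and $z_{t+1,i}\le z_{t,i}$. Otherwise $z_{t+1,i}\le e^{2\gamma}R/\tau\le2R/\tau$. Starting from $z_0=\delta\one$, we get $z_t\le(2R/\tau)\one$ for all $t\le n$. By \eqref{eq:admissible} this gives $s_t\le\Lambda\one$ for $t\le n$.

Suppose now that $\eta\,\partial_if(x_n)<-\gamma$ for some $i$, and let $n-k^3\le t<n$. Since $x_n\ge\theta^{n-t}x_t$, \eqref{eq:slow} and \eqref{eq:ind} imply
\[
\eta\,\partial_if(x_t)\le\eta\,\partial_if(x_n)+\frac\gamma8<-\frac{7\gamma}8 .
\]
By \eqref{eq:shrink}, $x_t$ is a convex combination of $y_t$ and $x_{t-1}$. Concavity of $\partial_if$ and \eqref{eq:ind} then give
\[
\eta\,\partial_if(y_t)\le(1+\theta)\,\eta\,\partial_if(x_t)-\theta\,\eta\,\partial_if(x_{t-1})
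\le-\frac{7\gamma}{8}(1+\theta)+\theta\gamma\le-\frac{3\gamma}4 .
\]
Moreover $\tau\Lambda\le1/(480k)\le\gamma/4$. So \eqref{eq:s} yields
\[
s_{t+1,i}\ge s_{t,i}-\tau\Lambda+\frac{3\gamma}4\ge s_{t,i}+\frac\gamma2 .
\]
Summing over the $k^3$ values of $t$, we find $s_{n,i}\ge k^3\gamma/2=k^2/8>\Lambda$, a contradiction.
\end{proof}

The next proposition is the key step. Its constant $\mu$ is proportional to $\tau^2$, as in the Euclidean case.

\begin{prop}[Triangle scaling along the iterates]\label{prop:scaling}
For all $n\ge0$,
\begin{equation}\label{eq:scaling}
f(x_{n+1}|y_n)\le\mu\,\theta\KL(z_{n+1}|z_n).
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: a point lying below the recent iterates.} By Proposition~\ref{prop:growth}, for $n-2k\le t\le n$ we have $z_t\ge e^{-4k\gamma}z_n=z_n/e$. Therefore
\[
x_{n-k}=\theta^kx_{n-2k}+\tau\sum_{l=0}^{k-1}\theta^lz_{n-k-l}\ge\theta^k\Big(x_{n-2k}+\frac{k\tau}e\,z_n\Big).
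\]
Define
\[
b=\theta^{2k+1}x_{n-2k},\qquad r=b+\frac{k\tau}3\,z_n .
\]
Since $2k+1\le k^3$, we have $\theta^{2k+1}\ge1-k^3\tau\ge39/40>e/3$. It follows that $\theta x_t\ge\theta^{k+1}x_{n-k}\ge r$ for $n-k\le t\le n$. By \eqref{eq:shrink},
\begin{equation}\label{eq:below}
y_t\ge r\quad(n-k\le t\le n),\qquad x_{n+1}\ge r .
\end{equation}
In addition, Proposition~\ref{prop:growth} and \eqref{eq:slow} give
\begin{equation}\label{eq:b}
\eta\nabla f(b)\ge-2\gamma\one .
\end{equation}

\emph{Step 2: coordinates that move have small curvature.} Let $h=z_{n+1}-z_n$, and let $i$ be an index with $h_i\neq0$. We claim that
\[
\eta\,\partial_if(y_t)\le\Lambda/k\qquad\text{for some }t\text{ with }n-k\le t\le n.
\]
If not, \eqref{eq:s} gives $s_{t+1,i}\le(s_{t,i}-\Lambda/k)_+$ for all these $t$. As $s_{n-k,i}\le\Lambda$, this forces $s_{n,i}=s_{n+1,i}=0$, and then $h_i=0$. This proves the claim.

By \eqref{eq:below} and the monotonicity of $\partial_if$, we deduce $\eta\,\partial_if(r)\le\Lambda/k$. Concavity of $\partial_if$ gives
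\[
\frac{k\tau}3\,(\nabla^2f(r)z_n)_i=\ps{\nabla\partial_if(r),r-b}\le\partial_if(r)-\partial_if(b).
\]
Combining this with \eqref{eq:b},
\begin{equation}\label{eq:curv}
\eta\tau\,(\nabla^2f(r)z_n)_i\le\frac3k\Big(\frac\Lambda k+2\gamma\Big)=\frac14+\frac3{2k^2}\le\frac12 .
\end{equation}

\emph{Step 3: conclusion.} We have $x_{n+1}-y_n=\tau h$. By \eqref{eq:below}, every point of the segment $[y_n,x_{n+1}]$ is $\ge r$. Taylor's formula, Lemma~\ref{lem:basic}(ii), Lemma~\ref{lem:basic}(i) with $z=z_n$, and \eqref{eq:curv} give
\[
f(x_{n+1}|y_n)\le\frac{\tau^2}2\ps{\nabla^2f(r)h,h}
\le\frac{\tau^2}2\sum_{i:\,h_i\ne0}(\nabla^2f(r)z_n)_i\frac{h_i^2}{z_{n,i}}
\le\frac\mu4\sum_i\frac{h_i^2}{z_{n,i}} .
\]
On the other hand $z_{n+1}\le e^{2\gamma}z_n\le e^{1/8}z_n$. Taylor's formula for $a\mapsto a\log a$ gives
\[
\KL(z_{n+1}|z_n)\ge\sum_i\frac{h_i^2}{2\max(z_{n,i},z_{n+1,i})}\ge\frac{e^{-1/8}}2\sum_i\frac{h_i^2}{z_{n,i}} .
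\]
Since $\theta e^{-1/8}\ge1/2$, inequality \eqref{eq:scaling} follows.
\end{proof}

\begin{remark}
Inequality \eqref{eq:scaling} fails for arbitrary points. Take $d=1$ and $f(x)=x\log x-x$, which satisfies \ref{A1}--\ref{A4}. As $x\to0$, the quantity $f(\theta x+\tau z'|\theta x+\tau z)$ tends to $\tau\KL(z'|z)$. This is of order $\tau$ and not $\tau^2$.
\end{remark}

\subsection{Convergence rates}

Let $\eps\in(0,\frac12]$, and let $G\ge1$ satisfy $\nabla f(R\one)\le G\one$. Let $k$ be the smallest integer $\ge4$ such that
\[
k^2\ge12\log\big(240\,k^3dGLR\,\eps^{-3/2}\big),
\]
and set
\begin{equation}\label{eq:choice}
\delta=\frac\eps{3dG},\qquad
\tau=\frac1{k^3}\min\Big\{\frac1{40L},\,\frac14\sqrt{\frac\eps L}\Big\},\qquad
N=\Big\lceil\frac1\tau\log\frac{3dGR}\eps\Big\rceil .
\end{equation}
Since $1/\tau\le40k^3L\eps^{-1/2}$, conditions \eqref{eq:admissible} hold. Moreover
\begin{equation}\label{eq:small}
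\mu\Lambda=\tfrac{40}3k^6L\tau^2\le\eps,\qquad \theta^n\le\frac{\eps}{3dGR}\quad\text{for }n\ge N .
\end{equation}
Finally $k^2=O(\log(dGLR/\eps))$, so that
\begin{equation}\label{eq:N}
N=O\Big(\Big(L+\sqrt{L/\eps}\Big)\log^{5/2}\frac{dGLR}\eps\Big)
\end{equation}
with a universal constant.

\begin{theorem}[Convergence rates for Algorithm~\ref{algo}]\label{thm:main}
Suppose that \ref{A1}--\ref{A4} hold. Run Algorithm~\ref{algo} with the parameters \eqref{eq:choice}, and let $n\ge N$.
\begin{enumerate}[(i)]
\item For every $x\in X$,
\[
f(x_n)\le f(x)+\eps\,(1+\norm x_1).
\]
\item For $0\le t<n$ let $\omega_t=\tau\theta^{n-1-t}$ and $\ell_t(x)=f(y_t)+\ps{\nabla f(y_t),x-y_t}$. Then
\[
\sum_{t=0}^{n-1}\omega_t\nabla f(y_t)\ge-\eps\one
\qquad\text{and}\qquad
f(x_n)\le\theta^nf(x_0)+\sum_{t=0}^{n-1}\omega_t\,\ell_t(\delta\one).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Let $u\ge\delta\one$ and $t\ge0$. The function minimized in \eqref{eq:z} differs from $\sum_iz_i\log z_i$ by an affine function, so its Bregman divergence is $\KL$. By first-order optimality, its value at $u$ exceeds its value at $z_{t+1}$ by at least $\KL(u|z_{t+1})$. We multiply this inequality by $\mu=\tau/\eta$ and discard the nonnegative term containing $\KL(z_{t+1}|\delta\one)$. This gives
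\begin{multline*}
\tau\ell_t(z_{t+1})+\mu\theta\KL(z_{t+1}|z_t)+\mu\KL(u|z_{t+1})\\
\le\tau\ell_t(u)+\mu\theta\KL(u|z_t)+\mu\tau\KL(u|\delta\one).
\end{multline*}
By \eqref{eq:x}, convexity of $f$ and Proposition~\ref{prop:scaling},
\begin{align*}
f(x_{t+1})&=\theta\ell_t(x_t)+\tau\ell_t(z_{t+1})+f(x_{t+1}|y_t)\\
&\le\theta f(x_t)+\tau\ell_t(z_{t+1})+\mu\theta\KL(z_{t+1}|z_t).
\end{align*}
Thus $V_t=f(x_t)+\mu\KL(u|z_t)$ satisfies $V_{t+1}\le\theta V_t+\tau\ell_t(u)+\mu\tau\KL(u|\delta\one)$. Since $z_0=\delta\one$ and $\sum_t\omega_t=1-\theta^n$, iterating gives
\begin{equation}\label{eq:master}
f(x_n)\le\theta^nf(x_0)+\sum_{t=0}^{n-1}\omega_t\,\ell_t(u)+\mu\KL(u|\delta\one).
\end{equation}

(i): Let $x'=\min(x,R\one)$ and $u=\max(x',\delta\one)$, so that $\delta\one\le u\le R\one$. By \ref{A4} we have $f(x')\le f(x)$. By monotonicity, $\nabla f(u)\le\nabla f(x_0)\le G\one$. Convexity then gives
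\[
f(u)\le f(x')+dG\delta\le f(x)+\frac\eps3,\qquad f(x_0)-f(u)\le dGR .
\]
Coordinates with $u_i=\delta$ contribute nothing to $\KL(u|\delta\one)$. The others satisfy $u_i\le x_i$ and $\log(u_i/\delta)\le\Lambda$. Hence $\KL(u|\delta\one)\le\Lambda\norm x_1$. Using $\ell_t\le f$ in \eqref{eq:master}, and then \eqref{eq:small},
\[
f(x_n)\le f(u)+\theta^ndGR+\mu\Lambda\norm x_1\le f(x)+\frac{2\eps}3+\eps\norm x_1 .
\]

(ii): The second inequality is \eqref{eq:master} with $u=\delta\one$. For the first, \eqref{eq:s} gives $s_{t+1}\ge\theta s_t-\eta\nabla f(y_t)$. Since $s_0=0$, we get $\mu s_n\ge-\sum_t\omega_t\nabla f(y_t)$. We conclude with $s_n\le\Lambda\one$ and \eqref{eq:small}.
\end{proof}

\begin{remark}[Scope]
The target accuracy is fixed in advance, and we count exact gradient evaluations. We have not tried to optimize the constants, which are large, or the power of the logarithm. We do not prove a matching lower bound for the class \ref{A1}--\ref{A4}.
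\end{remark}

\paragraph{Related work.}
The three-sequence form of Algorithm~\ref{algo} is that of Auslender and Teboulle \cite{AT} and Tseng \cite{Tse}. The deduction of a rate from an inequality like \eqref{eq:scaling} is standard. Hanzely, Richtárik and Xiao \cite{HRX} introduced triangle scaling. They observed accelerated convergence numerically on Poisson and design problems, and their guarantee for it involves gains that are known only after the run. The recent methods of Scieur \cite{Sci} and of Yamashita, Takahashi and Takeda \cite{YTT} are accelerated under additional geometric conditions. What is new here is the proof, in Propositions~\ref{prop:growth} and~\ref{prop:scaling}, that the required inequality holds a priori.

Lemma~\ref{lem:basic}(i) is the Schur test, familiar from the analysis of multiplicative updates \cite{LS}. Controlling a gradient through slow multiplicative changes, and keeping the variables above a small floor, are ideas from parallel linear programming \cite{LN,You,AK}. In those works they apply to the iterate itself, without momentum.

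\section{Detailed examples and applications}\label{sec:examples}

We write $\Delta$ for the probability simplex in $\R^d$, and $u_n=x_n/\norm{x_n}_1$. The first three problems are posed on $\Delta$, and homogeneity lets us remove this constraint. In each of them the optimal value is unchanged if we restrict to $\Delta\cap X$.

\subsection{Latent EM and Richardson--Lucy}

Let $A$ be a nonnegative $m\times d$ matrix with no zero row, and let $p\in\R^m$ be a probability vector. Consider
\begin{equation}\label{eq:em}
\min_{u\in\Delta}F(u)\coloneqq-\sum_{j=1}^mp_j\log(Au)_j .
\end{equation}
This is the latent EM problem of \cite[Section 4.8.3]{LAF} on finite spaces, that is, maximum likelihood for the weights of a mixture. It is also the log-optimal portfolio problem \cite{Cov} and the rate--distortion problem at fixed slope \cite{Bla}. After rescaling the columns of $A$ and normalizing the counts, it is the Poisson inverse problem solved by the Richardson--Lucy iteration \cite{Ric,Luc}.

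\begin{prop}[Accelerated rate for latent EM]\label{prop:em}
Let $\eps\in(0,\frac12]$ and $f(x)=\ps{\one,x}+F(x)$. After $n=O(\eps^{-1/2}\log^{5/2}(d/\eps))$ iterations of Algorithm~\ref{algo},
\[
F(u_n)-\min_\Delta F\le2\eps .
\]
The constant does not depend on $m$, $A$ or $p$.
\end{prop}

\begin{proof}
The function $f$ is smooth and convex, and
\[
\partial_if(x)=1-\sum_j\frac{p_jA_{ji}}{(Ax)_j}
\]
is concave and nondecreasing. The sum is homogeneous of degree $-1$, so $\nabla^2f(x)x=\one-\nabla f(x)$. The sum is also at most $1/x_i$. Thus \ref{A1}--\ref{A4} hold, with $L=R=G=1$.

For $u\in\Delta\cap X$ and $a>0$ we have $f(au)=a-\log a+F(u)\ge1+F(u)$, with equality at $a=1$. Theorem~\ref{thm:main}(i) gives $1+F(u_n)\le f(x_n)\le1+F(u)+2\eps$.
\end{proof}

In other words, a budget of $n$ iterations gives an error $O(\log^5(dn)/n^2)$. As in Richardson--Lucy, an iteration applies $A$ once and $A^\top$ once. No access to the entries is needed, so convolutions can be computed by the fast Fourier transform.

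\paragraph{Related work.}
EM attains the error $(\log d)/n$; see \cite{AKL,LAF}. Criado, Martínez-Rubio and Pokutta \cite{CMP} use momentum for the dual problem of proportional fairness. In our normalization they need $\tilde O(1/\eps)$ iterations. For least squares with nonnegative data, Diakonikolas, Li, Padmanabhan and Song \cite{DLPS} obtain a scale-invariant accelerated rate by randomized coordinate descent. Nesterov's method applied directly to \eqref{eq:em} has constants that depend on lower bounds for $(Au)_j$.

\subsection{Blahut--Arimoto}\label{sec:ba}

A classical--quantum channel is a list of density matrices $\rho_1,\dots,\rho_d$. A classical channel is the case where they are all diagonal. Let $M(x)=\sum_ix_i\rho_i$ and $S(\rho)=-\tr\rho\log\rho$. The capacity is
\[
C=\max_{u\in\Delta}\chi(u),\qquad\chi(u)=S(M(u))-\sum_iu_iS(\rho_i)\ge0 .
\]
After restricting to the range of $M(\one)$, we may assume that $M(x)$ is positive definite on $X$.

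\begin{prop}[Accelerated rate for channel capacity]
Let $\eps\in(0,\frac14]$ and
\[
f(x)=\tr\big(M(x)\log M(x)-M(x)\big)+\sum_ix_iS(\rho_i).
\]
After $n=O(\eps^{-1/2}\log^{5/2}(d/\eps))$ iterations of Algorithm~\ref{algo}, $C-\chi(u_n)\le4\eps$. The constant does not depend on the channel or on the output dimension.
\end{prop}

\begin{proof}
The function $f$ is smooth and convex, with
\[
\partial_if(x)=\tr\rho_i\big(\log M(x)-\log\rho_i\big).
\]
The logarithm is operator monotone and operator concave \cite[Chapter V]{Bha}, which gives \ref{A2}. We have $\partial_if(ax)=\partial_if(x)+\log a$, so $\nabla^2f(x)x=\one$. From $M(x)\succeq x_i\rho_i$ we get $\partial_if(x)\ge\log x_i$. Nonnegativity of the relative entropy between $\rho_i$ and $M(\one)/d$ gives $\partial_if(\one)\le\log d$. We can therefore take $L=R=1$ and $G=1+\log d$.

For $u\in\Delta\cap X$ we have $f(au)=a(\log a-1-\chi(u))\ge-e^{\chi(u)}$, with equality at $a=e^{\chi(u)}\ge1$. Theorem~\ref{thm:main}(i) at $x=e^{\chi(u)}u$ gives
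\[
-e^{\chi(u_n)}\le f(x_n)\le-(1-2\eps)\,e^{\chi(u)} .
\]
We conclude with $\log(1-2\eps)\ge-4\eps$.
\end{proof}

\paragraph{Related work.}
The Blahut--Arimoto algorithm \cite{Ari,Bla} is gradient descent on $f$ with the cost $\KL$, up to normalization, and it uses the same gradient. It needs $O(\eps^{-1}\log d)$ iterations. The same bound holds for classical--quantum channels \cite{RISB}. The smoothing method of \cite{SSML} also has a complexity of order $1/\eps$.

\subsection{D-optimal design}\label{sec:dopt}

Let $v_1,\dots,v_d$ span $\R^m$, and let $M(x)=\sum_ix_iv_iv_i^\top$. A D-optimal design maximizes $\det M(u)$ over $\Delta$. This is dual to finding the centered ellipsoid of least volume that contains the $v_i$.

\begin{prop}[Accelerated rate for D-optimal design]
Let $\eps\in(0,\frac12]$ and $f(x)=\ps{\one,x}-\log\det M(x)$. After $n=O(\eps^{-1/2}\log^{5/2}(d/\eps))$ iterations of Algorithm~\ref{algo},
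\[
\det M(u_n)^{1/m}\ge e^{-2\eps}\max_{u\in\Delta}\det M(u)^{1/m}.
\]
\end{prop}

\begin{proof}
The function $f$ is smooth and convex, with $\partial_if(x)=1-v_i^\top M(x)^{-1}v_i$. Matrix inversion is operator convex and operator decreasing, which gives \ref{A2}. The quantity $v_i^\top M(x)^{-1}v_i$ is homogeneous of degree $-1$ and at most $1/x_i$. As in Proposition~\ref{prop:em}, we can take $L=R=G=1$.

For $u\in\Delta\cap X$, the function $a\mapsto f(au)=a-m\log a-\log\det M(u)$ is minimal at $a=m$. Theorem~\ref{thm:main}(i) at $x=mu$ gives $\log\det M(u_n)\ge\log\det M(u)-\eps(1+m)$.
\end{proof}

\paragraph{Related work.}
D-optimal design is a motivating example for relative smoothness in \cite{LFN}. Cohen, Cousins, Lee and Yang \cite{CCLY} showed that $O(\eps^{-1}\log d)$ evaluations of the same gradient suffice. Their output also satisfies an approximate optimality condition in each coordinate, which is stronger than the guarantee on the determinant that we improve.

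\subsection{Packing and covering linear programs}

Let $A$ be a nonnegative $m\times d$ matrix with no zero row. After rescaling rows and columns, a covering program and its dual packing program take the form
\begin{equation}\label{eq:lp}
\min\{\norm x_1:\ x\ge0,\ Ax\ge\one\}=\max\{\norm v_1:\ v\ge0,\ A^\top v\le\one\}.
\end{equation}
A method is called \emph{width-independent} if its number of iterations is at most polylogarithmic in the dimensions and in the entries of $A$, for fixed accuracy. Here we use the full form of \ref{A3} with a large $L$, as well as the certificate in Theorem~\ref{thm:main}(ii).

\begin{theorem}[Packing and covering in $\tilde O(1/\eps)$ iterations]\label{thm:lp}
Let $\eps\in(0,\frac1{10}]$. There is a deterministic algorithm that finds feasible points $\hat x$ and $\hat v$ for the two programs in \eqref{eq:lp}, with $\norm{\hat x}_1\le(1+O(\eps))\norm{\hat v}_1$, in
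\[
O\Big(\frac{\log(em)}\eps\,\log^{5/2}\frac{md}\eps\Big)
\]
iterations. Each iteration consists of coordinatewise operations, one product with a fixed matrix $B$, and one product with $B^\top$. The matrix $B$ is obtained from $A$ by rescaling and deleting small entries.
\end{theorem}

In particular, the total work is $\tilde O(1/\eps)$ times the size of the input, and the parallel depth is $\tilde O(1/\eps)$.

\begin{proof}
\emph{Step 1: the objective.} Multiply $A$ by a constant so that $\min_j\max_iA_{ji}=1$. Let $B$ be the matrix obtained by setting to zero the entries of $A$ smaller than $\eps/d$. Then $\min_j\max_iB_{ji}=1$, and in particular $B\one\ge\one$. Let $\alpha=\eps^{-1}\log(em)$ and
\[
f(x)=\ps{\one,x}+\frac1\alpha\sum_{j=1}^m(Bx)_j^{-\alpha},\qquad v(x)_j=(Bx)_j^{-\alpha-1}.
\]
The function $f$ is smooth and convex. Its gradient $\nabla f(x)=\one-B^\top v(x)$ satisfies \ref{A2}, and $\nabla f\le\one$. By homogeneity, $\nabla^2f(x)x=(\alpha+1)(\one-\nabla f(x))$. So \ref{A3} holds with $L=\alpha+1$, and we can take $G=1$.

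Let $R=\max(m,d/\eps)$. If $x_i\ge R$ and $B_{ji}>0$, then $(Bx)_j\ge B_{ji}x_i\ge1$. Hence $B_{ji}v(x)_j\le B_{ji}/(Bx)_j\le1/m$, which proves \ref{A4}.

Run Algorithm~\ref{algo} for $n=N$ iterations. Since $\sqrt{L/\eps}\le L$, the bound \eqref{eq:N} is the announced one. Define
\[
\rho=\min_j(Bx_n)_j,\qquad\hat x=\frac{x_n}\rho,\qquad\bar v=\sum_{t=0}^{n-1}\omega_t\,v(y_t),\qquad\hat v=\frac{\bar v}{(1+\eps)^2}.
\]

\emph{Step 2: feasibility.} We have $A\hat x\ge B\hat x\ge\one$. Considering a row of $A$ whose largest entry is $1$, we also get $\norm{\hat x}_1\ge1$.

Since $\sum_t\omega_t\le1$, the first inequality in Theorem~\ref{thm:main}(ii) gives $B^\top\bar v\le(1+\eps)\one$. Hence $\norm{\bar v}_1\le\ps{B\one,\bar v}\le(1+\eps)d$, and
\[
A^\top\bar v\le B^\top\bar v+\frac\eps d\norm{\bar v}_1\one\le(1+\eps)^2\one .
\]
So $\hat v$ is feasible.

\emph{Step 3: the duality gap.} Let $\beta=\alpha/(\alpha+1)\in[\frac12,1)$. The weighted arithmetic--geometric mean inequality gives
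\begin{equation}\label{eq:lp-lower}
f(x_n)\ge\rho\norm{\hat x}_1+\frac{\rho^{-\alpha}}\alpha\ge\frac1\beta\norm{\hat x}_1^\beta .
\end{equation}
For the upper bound, a direct computation and Hölder's inequality give
\[
f(y)-\ps{\nabla f(y),y}=\frac1\beta\sum_jv(y)_j^\beta\le\frac{m^{1-\beta}}\beta\norm{v(y)}_1^\beta .
\]
Since $\nabla f\le\one$, it follows that
\[
\ell_t(\delta\one)\le d\delta+\frac{m^{1-\beta}}{\beta}\norm{v(y_t)}_1^\beta .
\]
We have $d\delta=\eps/3$. Also $f(x_0)\le dR+m\le2dR$, so $\theta^nf(x_0)\le2\eps/3$ by \eqref{eq:small}. We now use the second inequality in Theorem~\ref{thm:main}(ii), the concavity of $a\mapsto a^\beta$, and $\sum_t\omega_t\le1$. They give
\begin{equation}\label{eq:lp-upper}
f(x_n)\le\eps+\frac{m^{1-\beta}}\beta\norm{\bar v}_1^\beta .
\end{equation}
From \eqref{eq:lp-lower}, \eqref{eq:lp-upper} and $\norm{\hat x}_1\ge1$ we obtain $(1-\eps)\norm{\hat x}_1^\beta\le m^{1-\beta}\norm{\bar v}_1^\beta$. Finally $m^{(1-\beta)/\beta}=m^{1/\alpha}\le e^\eps$, so that
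\[
\norm{\hat x}_1\le e^\eps\Big(\frac{1+\eps}{1-\eps}\Big)^2\norm{\hat v}_1 .\qedhere
\]
\end{proof}

\paragraph{Related work.}
Luby and Nisan \cite{LN} gave the first width-independent parallel algorithm, with $\tilde O(\eps^{-4})$ iterations. Allen-Zhu and Orecchia \cite{AO15} reduced this to $\tilde O(\eps^{-3})$ by minimizing a smoothed objective, an idea that we also use. Mahoney, Rao, Wang and Zhang \cite{MRWZ} reached $\tilde O(\eps^{-2})$, which is the best earlier bound known to us. Work $\tilde O(1/\eps)$ times the input size was achieved by sequential randomized coordinate methods \cite{AO19,WRM}. Parallel methods with $\tilde O(1/\eps)$ iterations were known at the price of a factor equal to the width \cite{BSW}. Theorem~\ref{thm:lp} does not cover mixed packing--covering programs.

\appendix
\section{Proofs of Section~\ref{sec:class}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
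(i): The matrix $H=\nabla^2f(x)$ is symmetric, and its entries are nonnegative by \ref{A2}. Multiply the inequality
\[
h_ih_l\le\frac12\Big(h_i^2\frac{z_l}{z_i}+h_l^2\frac{z_i}{z_l}\Big)
\]
by $H_{il}$ and sum over $i$ and $l$.

(ii): Fix $h\in\R^d$, and let $a>0$ be so small that $x\pm ah\in X$. The function
\[
q(\xi)=f(\xi+ah)+f(\xi-ah)-2f(\xi)
\]
is defined for all $\xi\ge x$. Since each $\partial_if$ is concave, $\partial_iq\le0$ for all $i$. Hence $q(x')\le q(x)$. Divide by $a^2$ and let $a\to0$.

(iii): Let $\psi(a)=\partial_if(e^{-a}x)$ and $D=\psi(0)-\psi(\sigma)$. The function $\psi$ is nonincreasing and $\psi(0)\ge-1$. So $D\ge0$, and $\psi(a)_-\le1+D$ on $[0,\sigma]$. By \ref{A3},
\[
-\psi'(a)\le L\big(1+\psi(a)_-\big)\le L(2+D).
\]
Integrating, $D\le L\sigma(2+D)\le2L\sigma+D/2$, and thus $D\le4L\sigma$. By monotonicity, $\partial_if(x')\ge\psi(\sigma)=\partial_if(x)-D$.
\end{proof}

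\end{document}
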